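\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Expect}{\mathbb{E}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Randomly initialized Langevin and Glauber dynamics miss the algorithmic threshold for tensor PCA of order $k\ge 5$\\ at every fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Langevin and Glauber dynamics for recovering a rank-one spike from a Gaussian tensor of order $k$ in $n$ dimensions, when the starting point is independent of the data. We show that at every fixed temperature, including the glassy phase, a signal-to-noise ratio $\lambda\le n^{(k-3)/2-\epsilon}$ leaves the dynamics uncorrelated with the spike for time $\exp(n^{\gamma})$, with high probability. Spectral methods succeed once $\lambda$ exceeds about $n^{(k-2)/4}$. For every $k\ge5$, this proves the conjecture that local Markov chains at a fixed temperature do not reach the algorithmic threshold from a cold start. For sparse spikes we prove a gap for every $k\ge 3$. The proof compares the dynamics with an auxiliary process that does not see the spike. The two laws stay close because their distance is governed by the entropy dissipated, and only logarithmically by the time elapsed.

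This goes beyond the lower bound of Ben Arous, Gheissari and Jagannath \cite{BGJ20}, which starts the dynamics from the Gibbs measure conditioned on a band orthogonal to the spike. The conjectured exact exponent $(k-2)/2$ for a cold start remains open.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Local Markov chains are among the most widely used tools for optimization and inference in high dimensions. Given a function $U$ on a state space $\Omega$, which we call the energy, they aim at the Gibbs distribution proportional to $e^{U}$. We consider the two standard forms.
\begin{itemize}
\item \emph{Langevin dynamics.} Here $\Omega$ is a sphere and the process is the diffusion with generator
\begin{equation}
\Delta+\ip{\nabla U}{\nabla\,\cdot\,}.
\label{eq:langevin}
\end{equation}
\item \emph{Metropolis-type chains.} Here $\Omega$ is finite and $q$ is a symmetric stochastic matrix. From the state $x$, the chain proposes $y\sim q(x,\cdot)$ and moves there with probability
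\begin{equation}
\min\{1,e^{U(y)-U(x)}\}\qquad\text{or}\qquad \frac{e^{U(y)}}{e^{U(x)}+e^{U(y)}}.
\label{eq:accept}
\end{equation}
\emph{Glauber dynamics} is the second rule on $\{\pm1\}^n$, with $q$ flipping a uniformly chosen coordinate.
\end{itemize}
The usual way to prove that such a chain fails is to find a bottleneck. If the boundary of a set has small Gibbs probability relative to the set, then the chain started from the Gibbs distribution conditioned on that set takes a long time to leave. In practice, however, the chain is given a \emph{cold start}, that is, an initial state independent of the data. Such a state is exponentially atypical for the Gibbs distribution, and a bottleneck of subexponential depth says nothing about it.

\subsection{Spiked tensor model}
\label{sec:model}

Fix an integer $k\ge3$. In tensor PCA \cite{RM14} one observes
\begin{equation}
Y=\frac{\lambda}{n^{(k-1)/2}}\,x_*^{\otimes k}+W,
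\label{eq:model}
\end{equation}
where $\lambda\ge0$ and $W\in(\R^n)^{\otimes k}$ has iid $N(0,1)$ entries. The spike $x_*$ is independent of $W$. It is uniform either on the sphere $\mathbb{S}=\{x\in\R^n:\|x\|^2=n\}$ or on the hypercube $\{\pm1\}^n$. The quality of an estimate $x$ is measured by the overlap
\[
m(x)=\frac{\ip{x}{x_*}}{n}.
\]
At inverse temperature $\beta\ge 0$ the chains above are run with $U=\beta H_Y$, where
\begin{equation}
H_Y(x)=\frac{\ip{Y}{x^{\otimes k}}}{n^{(k-1)/2}}=H_W(x)+\lambda n\,m(x)^k .
\label{eq:H}
\end{equation}
The noise term $H_W$ is the Hamiltonian of the pure $k$-spin glass.

Recovery is statistically possible once $\lambda$ exceeds a constant. Polynomial-time algorithms succeed once $\lambda$ exceeds $n^{(k-2)/4}$, up to logarithmic factors \cite{RM14,HSS15,WEM19}. This is believed to be optimal and is called the \emph{algorithmic threshold}. Langevin dynamics is known to succeed when $\lambda\ge n^{(k-2)/2+\epsilon}$ \cite{BGJ20}.

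Can a local chain reach the algorithmic threshold in polynomial time from a cold start? For chains run at a fixed temperature the conjectured answer is no; see \cite{BGJ20,BCR20} and the recent account of Das and Schramm \cite{DS26}. The difficulty is that at low temperature the chain explores a spin glass far from equilibrium, and almost nothing is known about that evolution on polynomial time scales. This paper proves the conjecture for $k\ge5$ by an argument that needs no description of the evolution.

\subsection{Main results}
\label{sec:main}

For a time horizon $T\ge4$, put
\begin{equation}
L=4\log\big((1+\beta)\,n\,T\big),
\qquad
\delta_n=\beta\sqrt{1+\beta}\;\frac{\lambda}{n^{(k-3)/2}}\;L^{(k+1)/2}+\frac1n .
\label{eq:Ldelta}
\end{equation}
All probabilities below are over the spike, the noise and the dynamics.

\begin{theorem}
\label{thm:sphere}
There is a constant $C$ depending only on $k$ such that the following holds. Let $x_*$ be uniform on $\mathbb{S}$, and let $(X_t)$ be the Langevin dynamics on $\mathbb{S}$ with energy $\beta H_Y$, where $X_0$ is independent of $(x_*,W)$. Then for all $\beta,\lambda\ge0$ and $T\ge4$,
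\[
\Prob\Big\{\sup_{t\le T}|m(X_t)|>3\sqrt{L/n}\Big\}\le C\delta_n .
\]
\end{theorem}

The same bound holds on the hypercube, even for nonlocal proposals.

\begin{theorem}
\label{thm:cube}
There is a constant $C$ depending only on $k$ such that the following holds. Let $x_*$ be uniform on $\{\pm1\}^n$, and let $(X_t)$ be a Metropolis-type chain on $\{\pm1\}^n$ with energy $\beta H_Y$ and any fixed symmetric proposal matrix, where $X_0$ is independent of $(x_*,W)$. Then for all $\beta,\lambda\ge0$ and integers $T\ge4$,
\[
\Prob\Big\{\max_{t\le T}|m(X_t)|>\sqrt{L/n}\Big\}\le C\delta_n .
\]
\end{theorem}

Taking $T=\lceil\exp(n^\gamma)\rceil$ gives the following.

\begin{coro}
\label{cor:main}
Fix $k\ge4$, $\beta>0$, $0<\epsilon\le\frac{k-3}{2}$ and $0<\gamma<\frac{2\epsilon}{k+1}$. If $\lambda\le n^{(k-3)/2-\epsilon}$, then in both settings, with probability $1-o(1)$,
\[
|m(X_t)|\le 7\,n^{-(1-\gamma)/2}\qquad\text{for all } t\le\exp(n^\gamma).
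\]
\end{coro}

For $k\ge5$ we have $\frac{k-3}{2}-\frac{k-2}{4}=\frac{k-4}{4}>0$. Hence throughout the range
\[
n^{(k-2)/4+\epsilon}\le\lambda\le n^{(k-3)/2-\epsilon}
\]
a spectral method recovers the spike in polynomial time, while Langevin and Glauber dynamics need stretched exponential time to reach any constant overlap. The bound concerns the whole trajectory, so no choice of stopping rule helps, and neither do polynomially many iterations of any other symmetric proposal. When the spike is sparse, a polynomial gap appears already at $k=3$; see Theorem~\ref{thm:sparse}.

The results fall short of the full conjectured picture in two respects. The true threshold of the dynamics is expected to be $n^{(k-2)/2}$, which is larger than ours by a factor of $\sqrt n$. For this reason we obtain no gap for dense spikes of order $3$ or $4$.

\begin{remark}[Origin of the exponent]
The quantity $\delta_n$ is essentially a product of two factors.
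\begin{itemize}
\item \emph{The signal is weak where the chain lives.} A process that is independent of $x_*$ has overlap about $n^{-1/2}$. At this overlap the spike changes the energy \eqref{eq:H} by only $\eta\approx\lambda n^{-(k-2)/2}$.
\item \emph{A reversible process accumulates a weak signal only by dissipating entropy.} Girsanov's theorem compares the path laws with and without the spike at a cost of about $\eta\sqrt T$, which is useless for large $T$. We show that the laws at a single time differ by about $\eta\sqrt{E}$, up to logarithms. Here $E$ bounds the relative entropy of the initial law with respect to the Gibbs distribution. For every landscape of height $O(n)$, however rough, $E=O(n)$.
\end{itemize}
\end{remark}

\subsection{Related work}
\label{sec:related}

The closest earlier work is that of Ben Arous, Gheissari and Jagannath \cite{BGJ20}. They identified the exponent $(k-2)/2$ for Langevin dynamics and proved fast recovery above it. Below it they proved that recovery takes stretched exponential time, provided that the initial law is the Gibbs measure conditioned on a band around the equator $\{m=0\}$. That law depends on the unknown spike, and at low temperature it is believed to be hard to sample from. Theorem~\ref{thm:sphere} has a smaller exponent, but applies to the initialization that an algorithm would use. To our knowledge, no superpolynomial lower bound from a cold start in the glassy phase was known above the algorithmic threshold for any $k$.

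Modified dynamics can do better. Averaging over replicas was proposed for this purpose in \cite{BCR20}, and Das and Schramm \cite{DS26} show that annealed Glauber dynamics with averaging achieves the algorithmic threshold. This is consistent with our results, which bound the overlap of each state but not the direction of an average of many states. For $k=2$, local chains succeed at constant signal-to-noise ratio in suitable temperature ranges \cite{LMRRW24,RW25,GGY26}.

Bottleneck arguments, and hence unfavorable initial states, also underlie the lower bounds for sparse PCA \cite{BWZ23} and sparse tensor PCA \cite{CSZ24}. Lower bounds from a natural start are rarer. Examples are \cite{CMZ25}, for the Metropolis process started from the empty clique, and \cite{BMNW23}, for certain unimodal posteriors. Both use the particular structure of their models.

On the technical side, our starting point is the analysis of the randomly initialized EM algorithm by Wu and Zhou \cite{WZ19}, which builds on the random-sign sequences of Chen, Chi, Fan and Ma \cite{CCFM19}. Wu and Zhou run an auxiliary iteration in which the signs of the data along the signal direction are resampled, so that it is independent of the original signs. They bound its distance from the true iteration by a \emph{relative} error, which shrinks with the size of the current iterate and of its signal component. We keep both ingredients. Our auxiliary process is run on $W$ alone, and our error is proportional to the size of the spike term on the band where that process lives. The difference is in how the error is propagated. In \cite{WZ19} it is propagated along paths by a Lipschitz recursion, until the signal has grown. Such a recursion cannot be sustained for stretched exponential time in a spin glass, so we propagate it at the level of laws.

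Two of the lemmas used for this purpose have close relatives in stochastic thermodynamics. Lemma~\ref{lmm:response} bounds the response to a change of conductances by the entropy production, in the spirit of \cite{BS15,DeS20,PAE24}. Lemma~\ref{lmm:length} uses the time-rescaling idea behind the uncertainty relation for arbitrary initial states \cite{LGU20}. We prove the versions that we need. The further steps taken here are to combine them into a stability bound under changes of the \emph{energy}, with logarithmic dependence on time, and to turn that bound into hitting-time estimates for planted models.

\subsection{Notations}

The letters $c_0,C,C_0$ denote positive constants that depend only on $k$. The value of $C$ may change from line to line, and $n\ge 2$ throughout. On a finite set, $\int$ denotes summation. On $\mathbb{S}$ it denotes integration against the uniform probability measure, and $\nabla,\Delta$ are the spherical gradient and Laplacian. We write $\|f\|_1=\int|f|$ and $\osc(f)=\max f-\min f$. For a tensor $W$, $\|W\|$ is the maximum of $\ip{W}{v_1\otimes\cdots\otimes v_k}$ over unit vectors $v_1,\dots,v_k$.

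\subsection{Organization}

Section~\ref{sec:stability} states the stability bound for reversible processes and its three ingredients. Section~\ref{sec:finite} applies it to Metropolis-type chains, including the sparse model. Section~\ref{sec:sphere} treats Langevin dynamics. Section~\ref{sec:discuss} discusses what remains open. The proofs for Sections~\ref{sec:stability}--\ref{sec:sphere} are in Sections~\ref{sec:pf-stability}--\ref{sec:pf-sphere}, and Appendix~\ref{app:aux} contains two standard estimates.

\section{Stability of reversible processes: relative error bound}
\label{sec:stability}

We treat jump processes and diffusions together. A process is specified by a \emph{mass} $\mu:\Omega\to(0,\infty)$, a \emph{conductance} $c$, and a \emph{killing rate} $r:\Omega\to[0,\infty)$, in one of two settings.
\begin{itemize}
\item[(J)] The set $\Omega$ is finite and $c$ is a nonnegative function on unordered pairs. The process jumps from $x$ to $y$ at rate $c(x,y)/\mu(x)$. We put
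\[
\calE_c(f,g)=\sum_{\{x,y\}}c(x,y)\,(f(x)-f(y))\,(g(x)-g(y)).
\]
\item[(D)] The space is $\Omega=\mathbb{S}$ and $c$ is a positive function. All functions are smooth, and the initial density is positive. The generator is $\mu^{-1}\operatorname{div}(c\nabla\,\cdot\,)$. We put $\calE_c(f,g)=\int c\,\ip{\nabla f}{\nabla g}$.
\end{itemize}
The same formulas define $\calE_c$ for signed $c$.

In both settings the process is killed at rate $r(x)$ while it is at $x$. Let $\rho_0$ be a probability density, and let $\rho_t$ be the subprobability density of the surviving process at time $t$. Then $u_t=\rho_t/\mu$ solves
\begin{equation}
\int\mu\,g\,\partial_tu_t=-\calE_c(u_t,g)-\int\mu\,r\,u_t\,g\qquad\text{for all }g.
\label{eq:heat}
\end{equation}
The associated semigroup is symmetric and sub-Markovian, so it is a contraction on $L^1(\mu)$.

Let $V$ be a function on $\Omega$, and let $A$ be a function on the domain of $c$. For $z\in[0,1]$, let $\rho^z_t$ be the density of the process with
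\[
\mu^z=\mu e^{zV},\qquad c^z=c\,e^{zA},
\]
and with the same killing rate $r$ and initial density $\rho_0$.

\begin{theorem}[Stability of the law]
\label{thm:stability}
Assume that $|V|\le\eta$ and $|A|\le\eta$. Let $E\ge0$ and $\Lambda>0$ be such that, for every $z\in[0,1]$,
\begin{equation}
\rho_0\le e^{E}\frac{\mu^z}{\int\mu^z},\qquad r\le\Lambda,\qquad \big\|\partial_t\rho^z_t\big|_{t=0}\big\|_1\le\Lambda .
\label{eq:assume}
\end{equation}
If $\ell=\log(\Lambda T)\ge1$, then
\begin{equation}
\|\rho^1_T-\rho^0_T\|_1\le 8\eta\sqrt{\ell\,(E+\ell)} .
\label{eq:stability}
\end{equation}
\end{theorem}

No spectral gap or mixing property is assumed. The factor $\sqrt E$ cannot be improved in general. Consider the walk on $\{0,\dots,4N\}$ that starts at $0$ and steps right at rate $2$ and left at rate $1$, so that $E\asymp N$. At time $N$ its position is approximately $N(N,3N)$. Multiplying all conductances by $e^{\eta}$ with $\eta=N^{-1/2}$ shifts this law by a constant number of standard deviations.

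The proof rests on three lemmas about a single process. In them we assume that $\rho_0>0$ and that \eqref{eq:assume} holds for $z=0$, and we write $\ell=\log(\Lambda T)\ge1$. Define the \emph{dissipation}
\[
D(t)=4\,\calE_c(\sqrt{u_t},\sqrt{u_t})+\int r\rho_t,\qquad \calD=\int_0^TD(t)\,dt .
\]
The first lemma says that the total dissipation is limited by the initial entropy.

\begin{lemma}[Entropy budget]
\label{lmm:budget}
$\calD\le E+3\ell$.
\end{lemma}

The second lemma says that a change of the conductances and the killing rate has an effect only while entropy is being dissipated.

\begin{lemma}[Linear response]
\label{lmm:response}
Let $a_t$ be a function on the domain of $c$ and $b_t$ a function on $\Omega$, with $|a_t|,|b_t|\le\alpha(t)$. Suppose that $v_0=0$ and that, for all $g$,
\begin{equation}
\int\mu\,g\,\partial_tv_t=-\calE_c(v_t,g)-\int\mu\,r\,v_t\,g-\calE_{a_tc}(u_t,g)-\int\mu\,b_t\,r\,u_t\,g .
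\label{eq:response}
\end{equation}
Then $\|\mu v_t\|_1^2\le\int_0^t\alpha(s)^2D(s)\,ds$.
\end{lemma}

A change of the masses has an effect only while the law is moving. Speeding up time multiplies the conductances and the killing rate by a common factor, so Lemma~\ref{lmm:response} also bounds how far the law can move.

\begin{lemma}[Length of the trajectory]
\label{lmm:length}
$\displaystyle\int_0^T\|\partial_t\rho_t\|_1\,dt\le1+\sqrt{2\ell\calD}$.
\end{lemma}

\section{Analysis on finite state spaces}
\label{sec:finite}

\subsection{The auxiliary chain}

Suppose that the energy is $U_0+V$, where only $V$ depends on the hidden signal, and that $V$ is small on a set $B$ determined by the signal. The auxiliary chain uses the energy $U_0$. It knows nothing about $B$, so it rarely proposes a state outside $B$ if each fixed state is likely to lie in $B$. We kill both chains at the first such proposal. The killed chains then depend only on the energies within $B$, and Theorem~\ref{thm:stability} compares their survival probabilities. This gives a bound for any planted model with an additive signal.

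\begin{theorem}[Confinement from a cold start]
\label{thm:finite}
Fix a finite set $\Omega$, a symmetric stochastic matrix $q$, a function $U_0:\Omega\to\R$ and a state $x_0$. Let $V:\Omega\to\R$ and $B\subset\Omega$ be random, and assume that
\[
|V|\le\eta\le1\ \text{ on }B,\qquad \Prob\{x\notin B\}\le\delta\ \text{ for every }x\in\Omega .
\]
Given $(V,B)$, let $(X_t)$ be the chain with proposal $q$, energy $U_0+V$ and either rule in \eqref{eq:accept}, started at $x_0$. Then for every integer $T\ge4$,
\[
\Prob\{X_t\notin B\text{ for some }t\le T\}\le 6T\delta+16\,\eta\sqrt{\ell\,(E+\ell)},
\]
where $\ell=\log(4T)$ and $E=\log|\Omega|+\osc(U_0)+2$.
\end{theorem}

Theorem~\ref{thm:cube} is the case $B=\{|m|\le\sqrt{L/n}\}$.

\subsection{Sparse spikes}

Let $1\le s\le\sqrt n$, and let $\Omega_s$ be the set of vectors in $\{0,1\}^n$ with exactly $s$ ones. In sparse tensor PCA, $x_*$ is uniform on $\Omega_s$ and
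\[
Y=\theta\,x_*^{\otimes k}+W,\qquad \theta\ge0 .
\]
If $\theta\ge3\sqrt{\log n}$, then thresholding the diagonal entries of $Y$ at $\theta/2$ recovers $x_*$ with high probability. The natural energy is $\beta s^{-(k-1)/2}\ip{Y}{x^{\otimes k}}$, whose noise term has variance $\beta^2 s$.

\begin{theorem}[Sparse tensor PCA]
\label{thm:sparse}
Let $(X_t)$ be a Metropolis-type chain on $\Omega_s$ with this energy and any fixed symmetric proposal matrix, where $X_0$ is independent of $(x_*,W)$. With $L$ as in \eqref{eq:Ldelta}, for every integer $T\ge4$,
\[
\Prob\Big\{\max_{t\le T}\ip{X_t}{x_*}>L\Big\}\le C\Big(\beta\sqrt{1+\beta}\;\frac{\theta}{s^{(k-2)/2}}\;L^{k+1}+\frac1n\Big).
\]
\end{theorem}

Let $s=n^{a}$ with $0<a\le\frac12$, and let $\beta$ be at most polylogarithmic in $n$. For every $k\ge3$ the chain then fails for stretched exponential time whenever $\theta\le s^{(k-2)/2-\epsilon}$. This exceeds the signal strength needed for thresholding by a power of $n$.

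\section{Analysis on the sphere}
\label{sec:sphere}

For a diffusion, killing at the boundary of the band would make the dissipation $D$ infinite. We therefore cut off the spike term smoothly and kill at a finite rate.

Put $m_0=\sqrt{L/n}$. Fix a smooth compactly supported function $\chi$ with $\chi(a)=a^k$ for $|a|\le3$. Fix also a smooth function $h:\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $(-2,2)$. Define
\begin{equation}
\bar V=\beta\lambda n\,m_0^k\,\chi(m/m_0),\qquad r=h(m/m_0)/t_0,\qquad t_0=\frac{c_0}{(1+\beta)\sqrt n},
\label{eq:cutoff}
\end{equation}
where $c_0$ is a small constant. We compare three diffusions with the same initial law:
\begin{itemize}
\item the true dynamics $X$, with energy $\beta H_Y$;
\item the truncated dynamics $\bar X$, with energy $\beta H_W+\bar V$;
\item the auxiliary dynamics $\tilde X$, with energy $\beta H_W$.
\end{itemize}
The first two have the same law up to the time at which $|m|$ first reaches $3m_0$. The third is independent of $x_*$, so it is unlikely to be killed. By Theorem~\ref{thm:stability}, $\bar X$ is also unlikely to be killed. The next lemma converts this into a bound on the hitting time.

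\begin{lemma}
\label{lmm:kill}
Fix $x_*$ and $W$ with $\|W\|\le C_0\sqrt n$, where $C_0$ is the constant in Lemma~\ref{lmm:noise}. Assume that $\beta\lambda n\,m_0^k\max|\chi|\le1$, and let $\tau=\inf\{t:|m(\bar X_t)|\ge3m_0\}$. If $c_0$ is small enough, then
\[
\Prob\{\tau\le T\}\le4\,\Prob\{\bar X\text{ is killed by time }T+1\}.
\]
\end{lemma}

\section{Discussions and open problems}
\label{sec:discuss}

\paragraph{The exact exponent.}
At a fixed temperature, the cold-start exponent of Langevin dynamics now lies between $(k-3)/2$ and $(k-2)/2$. We expect the upper value to be correct. Our proof uses the noise only through bounds on its size, and it allows every unit of dissipated entropy to carry fresh information about the spike. Removing the factor $\sqrt n$ would seem to require showing that spin glass dynamics forgets most of this information. Any polynomial improvement would extend the gap to $k=4$.

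\paragraph{Very low temperature.}
Theorems~\ref{thm:sphere} and~\ref{thm:cube} allow $\beta$ to grow with $n$. At $\lambda=n^{(k-2)/4}$ they give failure for $\beta\le n^{(k-4)/6-\epsilon}$. For the posterior distribution, which corresponds to $\beta=\lambda$, they give failure for $\lambda\le n^{(k-3)/5-\epsilon}$, which is below the algorithmic threshold. They say nothing about zero temperature, and in particular about gradient descent.

\paragraph{Extensions.}
Theorem~\ref{thm:finite} permits auxiliary variables. For example, simulated tempering is a Metropolis chain on $\{\pm1\}^n\times\{1,\dots,J\}$ with energy $\beta_jH_Y(x)+w_j$. Suppose that the $\beta_j$ are bounded, that the weights $w_j=O(n)$ are fixed in advance, and that $J\le e^n$. Then $E=O(n)$, and the proof of Theorem~\ref{thm:cube} gives the same exponent. It would be interesting to treat arbitrary cooling schedules, and models such as single-index regression in which the noise in the landscape itself depends on the signal.

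\section{Proofs in Section~\ref{sec:stability}}
\label{sec:pf-stability}

When $\rho_0>0$, the solution $u_t$ of \eqref{eq:heat} is positive and smooth in all its arguments. In setting (J) it solves a linear system of ordinary differential equations. In setting (D) it solves a uniformly parabolic equation with smooth data on a compact manifold. This justifies the differentiations below, including those with respect to $z$.

\subsection{Proofs of Lemmas~\ref{lmm:budget}, \ref{lmm:response} and \ref{lmm:length}}

\begin{proof}[Proof of Lemma~\ref{lmm:budget}]
Multiplying $\mu$ and $c$ by the same constant changes neither $\rho_t$ nor $D(t)$, so we may assume that $\int\mu=1$. Let $F(t)=\int\mu\,u_t\log u_t$. Then $F(0)\le E$ by \eqref{eq:assume}, and $F(T)\ge-1/e$. Taking $g=1+\log u_t$ in \eqref{eq:heat} gives
\[
F'(t)=-\calE_c(u_t,\log u_t)-\int r\rho_t+\int\mu\,r\,u_t\log\frac1{u_t}.
\]
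We have $\calE_c(u,\log u)\ge4\,\calE_c(\sqrt u,\sqrt u)$. In setting (D) this is an identity, and in setting (J) it follows from $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$. Moreover $u\log(1/u)\le\ell u+e^{-\ell}$ for all $u>0$. Therefore
\[
D(t)\le-F'(t)+\ell\int r\rho_t+\Lambda e^{-\ell}.
\]
The integral $\int_0^T\!\int r\rho_t\,dt$ is the probability of being killed by time $T$, so it is at most $1$. Also $\Lambda Te^{-\ell}=1$. Hence $\calD\le E+1/e+\ell+1\le E+3\ell$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:response}]
We omit the time index. Let $f=v/u$ and $J(t)=\int\mu\,u f^2$. Since $\int\mu u\le1$, the Cauchy--Schwarz inequality gives $\|\mu v\|_1^2\le J(t)$. As $J(0)=0$, it suffices to show that $J'\le\alpha^2D$.

We have $J'=\int\mu\,(2f\,\partial_tv-f^2\,\partial_tu)$. Taking $g=2f$ in \eqref{eq:response} and $g=f^2$ in \eqref{eq:heat},
\begin{equation}
J'=\Big[-2\,\calE_c(uf,f)+\calE_c(u,f^2)-2\,\calE_{ac}(u,f)\Big]-\int\mu\,r\,u\,(f^2+2bf).
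\label{eq:Jprime}
\end{equation}
Since $f^2+2bf\ge-b^2$, the last term is at most $\alpha^2\int r\rho$. We claim that the bracket is at most $2\alpha^2\calE_c(\sqrt u,\sqrt u)$, which completes the proof.

In setting (J), fix a pair $\{x,y\}$ and write $\nabla g=g(x)-g(y)$. Then
\[
2\nabla(uf)\,\nabla f-\nabla u\,\nabla(f^2)=(u(x)+u(y))\,(\nabla f)^2 .
\]
The contribution of this pair to the bracket is therefore $c(x,y)$ times
\[
-(u(x)+u(y))(\nabla f)^2-2a\,\nabla u\,\nabla f\;\le\;\alpha^2\frac{(\nabla u)^2}{u(x)+u(y)}\;\le\;2\alpha^2(\nabla\sqrt u)^2 .
\]
In setting (D), the product rule shows that the integrand of the bracket is $c$ times
\[
-2u\|\nabla f\|^2-2a\ip{\nabla u}{\nabla f}\;\le\;\alpha^2\frac{\|\nabla u\|^2}{2u}\;=\;2\alpha^2\|\nabla\sqrt u\|^2 .
\]
This proves the claim in both settings.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:length}]
The function $\partial_tu_t$ also solves \eqref{eq:heat}. By contraction in $L^1(\mu)$ and \eqref{eq:assume}, $\|\partial_t\rho_t\|_1\le\Lambda$ for all $t$. The interval $[0,1/\Lambda]$ thus contributes at most $1$.

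Next let $v_t=t^2\partial_tu_t$. Then $v_0=0$, and $v$ solves \eqref{eq:response} with $a_t=b_t=2t$. Lemma~\ref{lmm:response} gives
\[
t^4\|\partial_t\rho_t\|_1^2\le4\int_0^ts^2D(s)\,ds .
\]
Dividing by $t^3$ and exchanging the order of integration,
\[
\int_0^Tt\,\|\partial_t\rho_t\|_1^2\,dt\le4\int_0^Ts^2D(s)\int_s^\infty\frac{dt}{t^3}\,ds=2\calD .
\]
Since $\int_{1/\Lambda}^Tdt/t=\ell$, the Cauchy--Schwarz inequality yields $\int_{1/\Lambda}^T\|\partial_t\rho_t\|_1\,dt\le\sqrt{2\ell\calD}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stability}}

We may assume that $\rho_0>0$. Indeed, in setting (J) we can mix $\rho_0$ with an $\epsilon$-fraction of the uniform law. Then \eqref{eq:assume} holds with $E$ and $\Lambda$ increased by $O(\epsilon)$, and we let $\epsilon\to0$.

Fix $z\in[0,1]$. The three lemmas apply to the process $(\mu^z,c^z,r)$, and we let $\calD$ denote its total dissipation. Write $u_t=\rho^z_t/\mu^z$ and $v_t=\partial_zu_t$, so that
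\begin{equation}
\partial_z\rho^z_T=V\rho^z_T+\mu^zv_T .
\label{eq:dz}
\end{equation}
Since $\rho_0$ does not depend on $z$, we have $v_0=-Vu_0$. Differentiating \eqref{eq:heat} with respect to $z$ gives
\begin{align*}
\int\mu^zg\,\partial_tv_t={}&-\calE_{c^z}(v_t,g)-\int\mu^z\,r\,v_t\,g\\
&-\calE_{Ac^z}(u_t,g)-\int\mu^z\,V\,r\,u_t\,g-\int\mu^z\,g\,V\,\partial_tu_t .
\end{align*}
By linearity, $v=v^{(1)}+v^{(2)}$, with the following two parts.

\emph{Conductances and killing.} The function $v^{(1)}$ starts from $0$ and solves \eqref{eq:response} with $a_t=A$ and $b_t=V$. By Lemma~\ref{lmm:response},
\[
\|\mu^zv^{(1)}_T\|_1\le\eta\sqrt{\calD}.
\]

\emph{Masses.} The function $v^{(2)}$ starts from $-Vu_0$ and solves the heat equation \eqref{eq:heat} with the source term $-V\partial_tu_t$. By Duhamel's formula, contraction in $L^1(\mu^z)$, and Lemma~\ref{lmm:length},
\[
\|\mu^zv^{(2)}_T\|_1\le\eta+\eta\int_0^T\|\partial_t\rho^z_t\|_1\,dt\le\eta\big(2+\sqrt{2\ell\calD}\big).
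\]

By Lemma~\ref{lmm:budget}, $\calD\le3(E+\ell)$. Substituting in \eqref{eq:dz} and using $\ell\ge1$,
\[
\|\partial_z\rho^z_T\|_1\le\eta\big(3+\sqrt\calD+\sqrt{2\ell\calD}\big)\le(3+\sqrt3+\sqrt6)\,\eta\sqrt{\ell(E+\ell)} .
\]
The constant is less than $8$. Integrating over $z\in[0,1]$ proves \eqref{eq:stability}. \qed

\section{Proofs in Section~\ref{sec:finite}}
\label{sec:pf-finite}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Run the chain in continuous time, with one step at each ring of an independent Poisson clock of rate one. Kill it at time $0$ if $x_0\notin B$, and otherwise at the first time a state outside $B$ is proposed. Let $p_1$ be the probability that it is killed by time $2T$. Let $p_0$ be the same probability for the auxiliary chain, which has energy $U_0$. Both probabilities include the average over $(V,B)$.

\medskip
\emph{Step 1: The auxiliary chain.} Without killing, the auxiliary chain and its proposals are independent of $B$. The expected number of proposals by time $2T$ is $2T$, and each lies outside $B$ with probability at most $\delta$. Hence $p_0\le(2T+1)\delta$.

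\medskip
\emph{Step 2: Comparison.} Condition on $(V,B)$. If $x_0\notin B$, both chains are killed at once, so assume that $x_0\in B$. The killed chain with energy $U$ is a process of type (J) on $B$, with
\[
\mu=e^U,\qquad c(x,y)=q(x,y)\,\psi\big(e^{U(x)},e^{U(y)}\big),\qquad r(x)=\sum_{y\notin B}q(x,y).
\]
Here $\psi(a,b)=\min\{a,b\}$ for the first rule in \eqref{eq:accept}, and $\psi(a,b)=ab/(a+b)$ for the second. In both cases $\psi$ is nondecreasing in each argument and homogeneous of degree one. Replacing $U_0$ by $U_0+V$ therefore multiplies $\mu$ by $e^V$ and $c$ by $e^A$ with $|A|\le\eta$, and leaves $r$ unchanged.

We check \eqref{eq:assume}. For $x\in B$ we have
\[
\frac{\mu^z(x)}{\int\mu^z}\ge\frac{e^{-\osc(U_0)-2\eta}}{|\Omega|}\ge e^{-E},
\]
while $\rho_0\le1$. The jump rate $c^z(x,y)/\mu^z(x)$ is a weighted geometric mean of its values at $z=0$ and $z=1$, so it is at most $q(x,y)$. The total rate of jumping or being killed is thus at most $1$, and we may take $\Lambda=2$.

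We apply Theorem~\ref{thm:stability} at time $2T$. The survival probabilities are the total masses of $\rho^0_{2T}$ and $\rho^1_{2T}$, so after averaging over $(V,B)$,
\[
p_1\le p_0+8\eta\sqrt{\ell(E+\ell)} .
\]

\medskip
\emph{Step 3: Discrete time.} By Chebyshev's inequality, the clock rings at least $T$ times by time $2T$ with probability at least $1-2/T\ge1/2$. This event is independent of the discrete chain. If it occurs and the discrete chain is outside $B$ at some step $t\le T$, then the continuous chain is killed by time $2T$. The probability in the theorem is therefore at most $2p_1$, and $2(2T+1)\le 6T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Put $\eta=\beta\lambda n(L/n)^{k/2}$, so that
\begin{equation}
\delta_n=\eta\sqrt{(1+\beta)nL}+1/n .
\label{eq:delta-eta}
\end{equation}
We may assume that $L\le n$ and $\eta\le1$, since otherwise the claim is trivial. By Lemma~\ref{lmm:noise}, with probability at least $1-e^{-n}$ we have $|H_W|\le Cn$ on the hypercube. Condition on such a $W$ and on $X_0$. The spike is still uniform.

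Apply Theorem~\ref{thm:finite} with
\[
U_0=\beta H_W,\qquad V=\beta\lambda n\,m^k,\qquad B=\{|m|\le\sqrt{L/n}\}.
\]
Then $|V|\le\eta$ on $B$. By Lemma~\ref{lmm:overlap} we may take $\delta=2e^{-L/2}\le2(nT)^{-2}$. Finally, $\ell\le L\le n$ and $E\le C(1+\beta)n$. The resulting bound is at most $C\delta_n$ by \eqref{eq:delta-eta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
For each $x\in\Omega_s$, the variable $s^{-(k-1)/2}\ip{W}{x^{\otimes k}}$ is $N(0,s)$. Since $|\Omega_s|\le n^s$, with probability at least $1-2/n$ all these variables are at most $2s\sqrt{\log n}$ in absolute value. Condition on such a $W$ and on $X_0$, and let $U_0$ be the noise term of the energy. In Theorem~\ref{thm:finite} we then have $\ell\le L$ and $E+\ell\le C(1+\beta)sL$.

Let $B=\{x:\ip{x}{x_*}\le L\}$ and $j=\lceil L\rceil$. Note that $j\ge e^2$, because $L\ge4\log8$. For fixed $x$, a union bound over the $j$-subsets of its support gives
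\[
\Prob\{x\notin B\}\le\binom sj\Big(\frac sn\Big)^j\le\frac1{j!}\le e^{-L}\le (nT)^{-4}.
\]
On $B$ the signal term $V=\beta\theta s^{-(k-1)/2}\ip{x}{x_*}^k$ is at most $\eta=\beta\theta s^{-(k-1)/2}L^k$. If $\eta>1$ the claim is trivial. Otherwise it follows from Theorem~\ref{thm:finite}, since $\eta\sqrt{\ell(E+\ell)}\le C\eta L\sqrt{(1+\beta)s}$.
\end{proof}

\section{Proofs in Section~\ref{sec:sphere}}
\label{sec:pf-sphere}

On $\mathbb{S}$ the overlap satisfies $\|\nabla m\|^2=(1-m^2)/n$ and $\Delta m=-\frac{n-1}{n}m$. Put
\[
\eta=\beta\lambda n\,m_0^k\max|\chi|,
\]
so that $|\bar V|\le\eta$. Since $m_0\ge n^{-1/2}$, the chain rule shows that whenever $\eta\le1$,
\begin{equation}
\|\nabla\bar V\|\le C,\qquad|\Delta\bar V|\le C\sqrt n .
\label{eq:Vbar}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lmm:kill}]
By It\^o's formula, $m(\bar X_t)$ is the sum of a martingale and a drift term. The quadratic variation of the martingale grows at rate $2\|\nabla m\|^2\le2/n$. By Lemma~\ref{lmm:noise} and \eqref{eq:Vbar}, the drift satisfies
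\[
\big|\Delta m+\ip{\beta\nabla H_W+\nabla\bar V}{\nabla m}\big|\le C(1+\beta).
\]
Over a time interval of length $t_0$, the drift moves $m$ by at most $Cc_0/\sqrt n$, which is at most $m_0/2$ for small $c_0$. By Kolmogorov's maximal inequality, the martingale moves by more than $m_0/2$ during this interval with probability at most
\[
\frac{2t_0/n}{m_0^2/4}=\frac{8t_0}{L}\le\frac12 .
\]
By the strong Markov property at $\tau$, on the event $\{\tau\le T\}$ the process stays in $\{|m|\ge2m_0\}$ throughout $[\tau,\tau+t_0]$ with conditional probability at least $1/2$. There the killing rate is $1/t_0$. Given such a path, the process is killed by time $\tau+t_0\le T+1$ with probability at least $1-1/e>1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
The law of $(x_*,W)$ is invariant under simultaneous rotations. The law of the process $m(X_t)$ is therefore the same for every starting point, and we may take $X_0$ to be uniform, that is, $\rho_0=1$. By \eqref{eq:delta-eta}, we may assume that $L\le n$ and $\eta\le1$. By Lemma~\ref{lmm:noise}, at the cost of probability $e^{-n}$ we may condition on a tensor $W$ with $\|W\|\le C_0\sqrt n$.

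\medskip
\emph{Step 1: The auxiliary dynamics.} The path of $\tilde X$ is independent of $x_*$, and $r$ vanishes on $\{|m|\le m_0\}$. By Lemma~\ref{lmm:overlap},
\[
\Prob\{\tilde X\text{ is killed by time }T+1\}\le\int_0^{T+1}\Expect\, r(\tilde X_t)\,dt\le\frac{2(T+1)e^{-L/2}}{t_0}\le\frac Cn .
\]

\medskip
\emph{Step 2: Comparison.} Condition on $x_*$, and apply Theorem~\ref{thm:stability} in setting (D) with
\[
\mu=c=e^{\beta H_W},\qquad V=A=\bar V .
\]
The process with parameter $z$ is the Langevin dynamics with energy $U_z=\beta H_W+z\bar V$, killed at rate $r$. Thus $z=0$ gives $\tilde X$ and $z=1$ gives $\bar X$.

The first condition in \eqref{eq:assume} holds with $E=C(1+\beta)n$, because $\osc(U_z)\le C(1+\beta)n$. Since $\rho_0=1$, the forward equation gives
\[
\partial_t\rho^z_t\big|_{t=0}=-\Delta U_z-r .
\]
By Lemma~\ref{lmm:noise}, \eqref{eq:cutoff} and \eqref{eq:Vbar}, the other two conditions hold with $\Lambda=C(1+\beta)n$. At time $T+1$ we then have $1\le\ell\le CL\le Cn$. Applying \eqref{eq:stability}, averaging over $x_*$, and using Step~1,
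\[
\Prob\{\bar X\text{ is killed by time }T+1\}\le\frac Cn+C\eta\sqrt{(1+\beta)nL}\le C\delta_n .
\]

\medskip
\emph{Step 3: The true dynamics.} The energies of $X$ and $\bar X$ agree on $\{|m|\le3m_0\}$. The first time at which $|m|\ge3m_0$ therefore has the same law for both processes. By Lemma~\ref{lmm:kill} and Step~2, this time is at most $T$ with probability at most $C\delta_n$.
\end{proof}

\appendix
\section{Auxiliary results}
\label{app:aux}

\begin{lemma}
\label{lmm:noise}
There is a constant $C_0$ such that $\|W\|\le C_0\sqrt n$ with probability at least $1-e^{-n}$. On this event, everywhere on $\mathbb{S}$,
\[
|H_W|\le Cn,\qquad\|\nabla H_W\|\le C\sqrt n,\qquad|\Delta H_W|\le Cn .
\]
\end{lemma}

\begin{proof}
The unit sphere has a $\frac1{2k}$-net with at most $(1+4k)^n$ points. By multilinearity, $\|W\|$ is at most twice the maximum of $\ip{W}{v_1\otimes\cdots\otimes v_k}$ over points $v_1,\dots,v_k$ of the net. Each of these variables is $N(0,1)$, so a union bound proves the first claim.

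For $\|x\|=\sqrt n$ we have $|H_W(x)|\le\sqrt n\,\|W\|$. The Euclidean gradient has norm at most $k\|W\|$, and the Euclidean Hessian has operator norm at most $k^2\|W\|/\sqrt n$. The spherical gradient is a projection of the Euclidean one. Since $H_W$ is homogeneous of degree $k$, its spherical Laplacian equals its Euclidean Laplacian minus $k(k+n-2)H_W/n$. The three bounds follow.
\end{proof}

\begin{lemma}
\label{lmm:overlap}
Let $x_*$ be uniform on $\mathbb{S}$ or on $\{\pm1\}^n$. For every fixed $x\in\mathbb{S}$ and $L>0$,
\[
\Prob\{|m(x)|>\sqrt{L/n}\}\le2e^{-L/2}.
\]
\end{lemma}

\begin{proof}
On the hypercube this is Hoeffding's inequality. On the sphere, $\sqrt n\,m(x)$ is symmetric, and its moment of order $2j$ equals
\[
(2j-1)!!\;\frac{n^j}{n(n+2)\cdots(n+2j-2)}\le(2j-1)!!\,.
\]
Its moment generating function is thus at most that of $N(0,1)$, and the Chernoff bound applies.
\end{proof}

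\begin{thebibliography}{99}

\bibitem{BMNW23}
A.~S. Bandeira, A.~Maillard, R.~Nickl, and S.~Wang.
On free energy barriers in Gaussian priors and failure of cold start MCMC for high-dimensional unimodal distributions.
\emph{Phil. Trans. R. Soc. A}, 381:20220150, 2023.

\bibitem{BS15}
A.~C. Barato and U.~Seifert.
Thermodynamic uncertainty relation for biomolecular processes.
\emph{Phys. Rev. Lett.}, 114:158101, 2015.

\bibitem{BGJ20}
G.~Ben Arous, R.~Gheissari, and A.~Jagannath.
Algorithmic thresholds for tensor PCA.
\emph{Ann. Probab.}, 48(4):2052--2087, 2020.

\bibitem{BWZ23}
G.~Ben Arous, A.~S. Wein, and I.~Zadik.
Free energy wells and overlap gap property in sparse PCA.
\emph{Comm. Pure Appl. Math.}, 76(10):2410--2473, 2023.

\bibitem{BCR20}
G.~Biroli, C.~Cammarota, and F.~Ricci-Tersenghi.
How to iron out rough landscapes and get optimal performances: averaged gradient descent and its application to tensor PCA.
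\emph{J. Phys. A}, 53:174003, 2020.

\bibitem{CCFM19}
Y.~Chen, Y.~Chi, J.~Fan, and C.~Ma.
Gradient descent with random initialization: fast global convergence for nonconvex phase retrieval.
\emph{Math. Program.}, 176:5--37, 2019.

\bibitem{CMZ25}
Z.~Chen, E.~Mossel, and I.~Zadik.
Almost-linear planted cliques elude the Metropolis process.
\emph{Random Structures \& Algorithms}, 66(2):e21274, 2025.

\bibitem{CSZ24}
Z.~Chen, C.~Sheehan, and I.~Zadik.
On the low-temperature MCMC threshold: the cases of sparse tensor PCA, sparse regression, and a geometric rule.
arXiv:2408.00746, 2024.

\bibitem{DS26}
A.~Das and T.~Schramm.
Averaged annealed Markov chains achieve the algorithmic threshold for tensor PCA, Part I: Glauber dynamics.
arXiv:2610.16705, 2026.

\bibitem{DeS20}
A.~Dechant and S.~Sasa.
Fluctuation--response inequality out of equilibrium.
\emph{Proc. Natl. Acad. Sci. USA}, 117(12):6430--6436, 2020.

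\bibitem{GGY26}
R.~Gheissari, C.~Grant, and T.~Yu.
Mixing times of Langevin dynamics for spiked matrix models.
arXiv:2604.20008, 2026.

\bibitem{HSS15}
S.~B. Hopkins, J.~Shi, and D.~Steurer.
Tensor principal component analysis via sum-of-squares proofs.
In \emph{COLT}, 2015.

\bibitem{LGU20}
K.~Liu, Z.~Gong, and M.~Ueda.
Thermodynamic uncertainty relation for arbitrary initial states.
\emph{Phys. Rev. Lett.}, 125:140602, 2020.

\bibitem{LMRRW24}
K.~Liu, S.~Mohanty, P.~Raghavendra, A.~Rajaraman, and D.~X. Wu.
Locally stationary distributions: a framework for analyzing slow-mixing Markov chains.
In \emph{FOCS}, 2024.

\bibitem{PAE24}
K.~Ptaszy\'nski, T.~Aslyamov, and M.~Esposito.
Dissipation bounds precision of current response to kinetic perturbations.
\emph{Phys. Rev. Lett.}, 133:227101, 2024.

\bibitem{RW25}
A.~Rajaraman and D.~X. Wu.
Markov chains approximate message passing.
arXiv:2512.02384, 2025.

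\bibitem{RM14}
E.~Richard and A.~Montanari.
A statistical model for tensor PCA.
In \emph{NeurIPS}, 2014.

\bibitem{WEM19}
A.~S. Wein, A.~El Alaoui, and C.~Moore.
The Kikuchi hierarchy and tensor PCA.
In \emph{FOCS}, 2019.

\bibitem{WZ19}
Y.~Wu and H.~H. Zhou.
Randomly initialized EM algorithm for two-component Gaussian mixture achieves near optimality in $O(\sqrt n)$ iterations.
arXiv:1908.10935, 2019.

\end{thebibliography}

\end{document}
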